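\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pa}{\partial}
\newcommand{\dr}{\mathrm{dr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Action-Angle Variables and Polygonal Limit Shapes of the Six Vertex Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the limit shape equation of the 6-vertex model for all weights with $|\Delta|<1$. On a cylinder we construct action-angle variables near every generic analytic point of the phase space, as conjectured by Reshetikhin and Sridhar, and we find when their Hamiltonians form a complete set. We then treat an arbitrary rectilinear polygon with boundary conditions of domain wall type. Each component of the liquid region is described by a finite Blaschke product and a linear Dirichlet problem with piecewise constant data, and the arctic curve is piecewise analytic. This extends the description of polygonal limit shapes of dimer models to the whole disordered phase.
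\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

To leading order, the height function of a large 6-vertex model is a deterministic surface. This limit shape minimizes the integral of a convex function of the gradient, the surface tension, under the constraint that the gradient lies in a square \cite{CKP}\cite{LT}. For dimer models the Euler-Lagrange equation is the complex Burgers equation. Kenyon and Okounkov \cite{KO} used it to find limit shapes in polygons, and a general structure theory was given by Astala, Duse, Prause and Zhong \cite{ADPZ}.

For the interacting model, Reshetikhin and Sridhar \cite{RS} found infinitely many conserved quantities on a cylinder, see also \cite{KRS}. They conjectured that the equation has action-angle variables or a Lax pair, and they asked which gradient constraints are compatible with integrability. Exact results for this model concern special domains. Arctic curves were predicted in \cite{CP}\cite{CS}, and established for square ice on three-bundle domains in \cite{Ag}. Bufetov and Obukhov \cite{BO} found the limit shape of square ice in the domain wall square. The same domain with general weights is the subject of \cite{Bu}.

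This paper has two main results, both for all weights with $|\Delta|<1$. Theorem \ref{thm:aa} constructs action-angle variables on the cylinder. It also shows that the Hamiltonians of \cite{RS} are complete on one open part of the phase space and incomplete on another, and it supplies the missing integrals. Theorem \ref{thm:poly} describes the limit shape in every rectilinear polygon whose sides carry frozen boundary conditions. Here the gradient constraint does not destroy the linear structure, but turns into a Dirichlet condition for a linear equation. What remains to be found is a finite set of parameters, subject to an equal number of equations. As an example we solve the model in a cross, where symmetry fixes all parameters.

We use several known ideas. The local linearization of a gradient variational problem goes back to Amp\`ere and was developed by Kenyon and Prause \cite{KP}, who also proposed solving polygons by means of tangent planes. For the 5-vertex model see \cite{GKW}, and for the hodograph method in hydrodynamic systems see \cite{Ts}. The formula for the surface tension comes from the physics literature \cite{SYY}\cite{No}\cite{NK}. Its description by a conductivity depending on one variable appears for square ice in \cite{BO}. We need it at all slopes and weights, so we include a proof. The proof of Theorem \ref{thm:poly} shares with \cite{ADPZ} the use of the regularity theory of \cite{DS} and the aim of showing that the gradient map is proper. The surface tensions in \cite{ADPZ} have constant Hessian determinant, which is not the case here. We rely instead on a count of saddle points in the manner of Rad\'o and Alessandrini \cite{Al}.

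The paper is organized as follows. Section \ref{sec:model} recalls the model and the variational problem. Section \ref{sec:st} gives the surface tension and the local linearization. Action-angle variables are constructed in Section \ref{sec:ham}, and polygons are treated in Section \ref{sec:poly}. The Conclusion lists what is left open. The Bethe ansatz computation is in Appendix \ref{app}.

\section{The 6-vertex model}\label{sec:model}

\subsection{Height functions and weights}
A height function is an integer function on the faces of $\ZZ^2$ whose increments in the positive $x$ and $y$ directions are $0$ or $1$. An edge is occupied if the heights on its two sides differ. A vertex has weight $a$ if its edges are all occupied or all empty. It has weight $b$ if exactly its two horizontal or its two vertical edges are occupied, and weight $c$ otherwise. Up to a common factor, the positive weights with $|\Delta|<1$, where $\Delta=(a^2+b^2-c^2)/2ab$, are
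\[
a=\sin(\gamma-u),\quad b=\sin u,\quad c=\sin\gamma,\qquad 0<u<\gamma<\pi,\quad \Delta=-\cos\gamma .
\]
We fix $\gamma$ and call $u$ the spectral parameter. A macroscopic gradient $(s,t)=(\pa_xh,\pa_yh)$ lies in the square $Q=[0,1]^2$, with interior $Q^\circ$.

\subsection{The variational principle}
The surface tension $\sigma=\sigma_u$ is a continuous convex function on $Q$ with the following two properties \cite{LT}. Consider rectangles of fixed shape and area $A\to\infty$.
\begin{enumerate}[(V1)]
\item If the boundary heights stay within bounded distance of an affine function of slope $\nu\in Q^\circ$, the partition function is $\exp(-A\sigma(\nu)+o(A))$.
\item The total weight of all height functions, modulo constants, with average gradient $\nu+o(1)$ is at most $\exp(-A\sigma(\nu)+o(A))$.
\end{enumerate}
Thus $\sigma$ is the Legendre transform of the free energy on the torus, as in \cite{RS}. The symmetries of the weights give
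\begin{equation}\label{sym}
\sigma_u(s,t)=\sigma_u(t,s)=\sigma_u(1-s,1-t)=\sigma_{\gamma-u}(1-s,t).
\end{equation}

Let $D$ be a bounded Lipschitz domain and $\chi$ a function on $\pa D$. A Lipschitz function is \emph{admissible} if it equals $\chi$ on $\pa D$ and its gradient lies in $Q$. The \emph{limit shape} is the admissible function $h$ that minimizes $\int_D\sigma(\nabla h)$. If some admissible function has its gradient in $Q^\circ$ throughout $D$, the rescaled random height function concentrates near the minimizers \cite{LT}.

The smallest and the largest admissible functions $h_-$ and $h_+$ are called the obstacles. We will see that $\sigma$ is $C^2$ with positive definite Hessian in $Q^\circ$. For such $\sigma$, De Silva and Savin \cite{DS} proved the following, see also \cite{ADPZ}.
\begin{enumerate}[(R1)]
\item The minimizer $h$ is unique.
\item The function $\operatorname{dist}(\nabla h,\pa Q)$ agrees almost everywhere with a continuous function on $D$. On the set $\LL$ where this function is positive, $h$ is $C^1$.
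\item The function $h$ is $C^1$ on the set $\{h_-<h<h_+\}$.
\end{enumerate}
The set $\LL$ is the \emph{liquid region}. In it $h$ solves the limit shape equation
\begin{equation}\label{EL}
\operatorname{div}\nabla\sigma(\nabla h)=0 .
\end{equation}

\section{The surface tension and the linear equation}\label{sec:st}

\subsection{Dressed functions}
Put
\[
K_\alpha(\lambda)=\frac{\sin2\alpha}{\pi(\cosh2\lambda-\cos2\alpha)},\qquad K=K_\gamma,\qquad
P(\lambda)=2\pi\int_0^\lambda K_{\gamma/2},\qquad P_u(\lambda)=P(\lambda-iu).
\]
The function $P$ is holomorphic for $|\Im\lambda|<\gamma/2$, and $\|K_\alpha\|_{L^1(\RR)}=|1-2\alpha/\pi|<1$ for $0<\alpha<\pi$.

Let $B=q+iv$ with $q\geq0$. For $f$ holomorphic near the horizontal segment from $-\bar B$ to $B$, define $f^{\dr}$ by
\[
f^{\dr}(\lambda)+\int_{-\bar B}^{B}K(\lambda-\mu)f^{\dr}(\mu)\,d\mu=f(\lambda),
\]
and set
\[
f_+=f^{\dr}(B),\qquad \langle f,g\rangle=\int_{-\bar B}^{B}f\,g^{\dr}\,d\lambda,\qquad Z=1_+,\qquad \kappa=\frac{\pi}{Z^2}.
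\]
The form $\langle f,g\rangle$ is symmetric, and $Z$ and $\kappa$ depend only on $q$. We call $f$ \emph{real} if $f(-\bar\lambda)=\overline{f(\lambda)}$. The functions $1$, $P'$, $P_u'$, $iP$ and $iP_u$ are real.

\begin{lemma}\label{lem:end}
The function $Z(q)$ is positive and analytic for $q\geq0$, and $|(\log Z)'|\leq Ce^{-\delta q}$ for some $\delta>0$. If $f$ and $g$ are real, $F'=f$ and $iF$ is real, then
\begin{equation}\label{end}
d\langle f,g\rangle=2\Re(f_+g_+\,dB),\qquad \langle f,1\rangle=2Z\Re F_+,\qquad d\,\frac{\Im F_+}{Z}=\frac{\Im(f_+\,dB)}{Z}.
\end{equation}
\end{lemma}

\begin{proof}
Treat the endpoints $B_+=B$ and $B_-=-\bar B$ as independent complex variables. Write $f_-=f^{\dr}(B_-)$ and $R(\lambda,\mu)=K(\cdot-\mu)^{\dr}(\lambda)$. Differentiating the integral equation gives
\[
\pa_{B_\pm}f^{\dr}=\mp R(\cdot,B_\pm)f_\pm,\qquad \pa_\lambda f^{\dr}=(f')^{\dr}+R(\cdot,B_+)f_+-R(\cdot,B_-)f_- .
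\]
Hence, with $r(q)=R(B_+,B_-)$,
\[
d\langle f,g\rangle=f_+g_+\,dB_+-f_-g_-\,dB_-,\qquad df_+=(f')_+\,dB-2rf_-\,dq .
\]
For real $f$ we have $f_-=\overline{f_+}$, which gives the first identity. Taking $f=1$ gives $Z'=-2rZ$, with $Z(0)=1$. The Neumann series bounds $|r(q)|$ by $\sum_{n\geq1}|K|^{*n}(2q)$. This decays exponentially, because $\int|K|e^{\delta|\lambda|}d\lambda<1$ for small $\delta$. Finally, apply the formula for $df_+$ to $iF$. Its real part gives the third identity. Its imaginary part gives $d(Z\Re F_+)=Z\Re(f_+dB)$, and the second identity follows since both of its sides vanish at $q=0$.
\end{proof}

\subsection{The disc of slopes}
The map $\zeta=e^{-\pi B/\gamma}$ identifies the half-cylinder $q>0$, $v\in\RR/2\gamma\ZZ$ with the punctured unit disc. By Lemma \ref{lem:end}, $\kappa$ is a positive H\"older function on the closed disc $\overline\DD$, analytic away from the center.

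Let $*$ be the Hodge star, so that $*dq=dv$. A function $f$ is \emph{$\kappa$-harmonic} if $d(\kappa*df)=0$, and its conjugate $f^*$ is defined by $df^*=\kappa*df$. Such functions are $C^{1,\alpha}$, and analytic away from the center. Bounded ones obey the maximum principle, with finitely many exceptional boundary points allowed. They extend analytically across any boundary arc on which they are constant.

Let $\omega(q,v)$ be the bounded $\kappa$-harmonic function on $\DD$ with boundary values $0$ for $|v|<\gamma/2$ and $1$ on the other half of the circle. Normalize its conjugate by $\omega^*(q,0)=0$. Then $\omega$ is even in $v$ and $\omega^*$ is odd, and the shift $v\to v+\gamma$ replaces $(\omega,\omega^*)$ by $(1-\omega,-\omega^*)$. Define
\begin{equation}\label{st}
s=\omega(q,v),\qquad t=\omega(q,v-u),\qquad V=\omega^*(q,v-u),\qquad H=-\omega^*(q,v),
\end{equation}
so that
\begin{equation}\label{CR}
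dV=\kappa*dt,\qquad dH=-\kappa*ds .
\end{equation}
The four \emph{marked points} $v=\pm\gamma/2$, $u\pm\gamma/2$ cut the circle into four arcs. On these arcs $(s,t)$ equals the four corners of $Q$ in cyclic order.

\begin{lemma}\label{lem:disc}
\begin{enumerate}[a)]
\item For $|v|<\gamma/2$ we have $\omega=\langle P',1\rangle/2\pi$ and $\omega^*=\Im P_+/Z$. In particular $\pa_q\omega(0,v)=P'(iv)/\pi$.
\item The map $(s,t)$ is a $C^{1,\alpha}$ diffeomorphism of $\DD$ onto $Q^\circ$.
\item At a small distance $\delta$ from a boundary jump of $\omega$ we have $|d\omega|\leq C/\delta$ and $|\pa_v\omega|\geq q/C\delta^2$. Also $|\omega^*|\to\infty$ as $\delta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) By (\ref{end}), $\langle P',1\rangle/2\pi$ is $\kappa$-harmonic with conjugate $\Im P_+/Z$, and it vanishes at $q=0$. It equals
\[
\frac12\int_{-q}^q\big(K_{\gamma/2+v}(\lambda)+K_{\gamma/2-v}(\lambda)\big)\,1^{\dr}(\lambda+iv)\,d\lambda ,
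\]
so it is bounded. As $v\to\pm\gamma/2$ one kernel tends to the delta function and the other to $K$. The equation for $1^{\dr}$ then shows that the limit is $1/2$. By symmetry $\omega=1/2$ on these two rays as well, and the maximum principle gives the claim.

b) Hopf's lemma in the half-disc gives $d\omega\neq0$ at the center. Since $t$ is $s$ rotated by an angle in $(0,\pi)$, the Jacobian does not vanish there. Suppose it vanishes elsewhere. Then a nontrivial linear combination $f$ of $s$ and $t$ has a critical point $\zeta_0$. Around $\zeta_0$ there are at least four sectors in which $f-f(\zeta_0)$ has alternating signs. By the maximum principle each sector is joined, without change of sign, to a boundary arc. So the signs on the four arcs alternate, which is impossible for an affine function on the corners of a square. Finally the map is proper, since at each boundary point $s$ or $t$ tends to $0$ or $1$. A proper local diffeomorphism onto $Q^\circ$ is a diffeomorphism.

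c) Rescale by $\delta$ around the jump. The rescaled functions converge to the bounded harmonic function on a half-plane with step boundary values, which is an angle divided by $\pi$. The convergence is in $C^2$ up to the flat boundary on half-annuli. This gives the two estimates, and it shows that the radial derivative of $\omega^*$ has constant sign and order $1/\delta$.
\end{proof}

\begin{proposition}\label{prop:sigma}
In the parametrization (\ref{st}), $\nabla\sigma_u(s,t)=(V,H)$.
\end{proposition}

The proof is in Appendix \ref{app}. It follows that $\sigma$ is $C^{2,\alpha}$ in $Q^\circ$ and analytic away from the center. By (\ref{CR}) its Hessian determinant is $\kappa^2$, so the Hessian is positive definite. As $(s,t)$ approaches a point of an open side of $Q$, the point $\zeta$ approaches a marked point. By Lemma \ref{lem:disc}c), the normal derivative of $\sigma$ then becomes infinite, while the tangential one stays bounded.

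\subsection{Linearization}
Let $h$ be a $C^2$ solution of (\ref{EL}), and let $z(x,y)\in\DD$ be the point that corresponds to $\nabla h(x,y)$. Give the domain of $h$ the complex structure in which $s_\zeta\,dx+t_\zeta\,dy$ has type $(1,0)$. This makes sense because $s_\zeta/t_\zeta$ is not real. Let $g=h-xs-yt$ be the intercept of the tangent plane. The next lemma is due to \cite{KP} for general $\sigma$.

\begin{lemma}\label{lem:lin}
The map $z$ is holomorphic, $g$ is $\kappa(z)$-harmonic, and
\begin{equation}\label{env}
dg+x\,ds+y\,dt=0,\qquad h=g+xs+yt .
\end{equation}
Conversely, let $g$ be $\kappa$-harmonic on a surface immersed in $\DD\setminus\{0\}$. Then (\ref{env}) defines $x$, $y$ and $h$, and $h$ solves (\ref{EL}) wherever $(x,y)$ are local coordinates.
\end{lemma}

\begin{proof}
Equality of mixed derivatives and (\ref{EL}) read
\[
ds\wedge dx+dt\wedge dy=0,\qquad dV\wedge dy-dH\wedge dx=0 .
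\]
By (\ref{CR}) these are the real and imaginary parts of $dz\wedge(s_\zeta\,dx+t_\zeta\,dy)=0$, so $z$ is holomorphic. Formula (\ref{env}) follows from the definition of $g$. It gives $\kappa*dg=x\,dH-y\,dV$, and this form is closed exactly when (\ref{EL}) holds. This proves both directions.
\end{proof}

\section{The Hamiltonian framework and action-angle variables}\label{sec:ham}

\subsection{The Hamiltonians}
As in \cite{RS}, let $x$ be time and let $y$ have period $L$. Fix $m\in(0,1)$. The phase space consists of real analytic pairs $(h(y),p(y))$ with $p$ periodic, $h(y+L)=h(y)+Lm$ and $0<h'<1$. Its symplectic form is $\int_0^L\delta p\wedge\delta h\,dy$. The Hamiltonians of \cite{RS} are
\[
\mathcal H_u=\int_0^L\tau_u(p,h')\,dy,\qquad \tau_u(p,t)=\max_s\big(ps-\sigma_u(s,t)\big),
\]
and the flow of $\mathcal H_u$ is equation (\ref{EL}) with $p=V$.

In this section we rotate the disc so that $(t,V)=(\omega,\omega^*)$ for all $u$. This is a diffeomorphism of $\DD$ onto $(0,1)\times\RR$, because $\pa_s\sigma$ increases from $-\infty$ to $\infty$ at fixed $t$. A point of the phase space therefore defines a loop $z(y)$ in $\DD$. We call the point \emph{generic} if its loop is immersed and avoids the center.

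In these coordinates $s=s_u=\omega(q,v+u)$, and Proposition \ref{prop:sigma} gives $d\tau_u=s_u\,dV+s_u^*\,dt$. More generally, for every bounded $\kappa$-harmonic function $f$ on $\DD$ the form $f\,dV+f^*dt$ is closed, by (\ref{CR}). Let $\tau_f$ be a primitive and put $\mathcal H_f=\int_0^L\tau_f\,dy$. Up to a constant, $\mathcal H_u=\mathcal H_{s_u}$.

\subsection{Action-angle variables}
Let $A$ be an annulus immersed in $\DD\setminus\{0\}$, and let $\mathcal V$ be the Banach space of bounded $\kappa$-harmonic functions on $A$. It carries Green's form
\[
\Omega(G_1,G_2)=\oint\kappa\,(G_2*dG_1-G_1*dG_2),
\]
where the integral is over any loop going once around $A$.

\begin{theorem}\label{thm:aa}
Let $(h_0,p_0)$ be a generic point, and let $A$ be a thin annulus around its loop. There is an injective smooth map $G\mapsto(h,p)$ from a neighborhood of $0$ in $\mathcal V$ to the phase space, sending $0$ to $(h_0,p_0)$, with the following properties.
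\begin{enumerate}[a)]
\item Fix a complex strip around $\RR$ to which $(h_0,p_0)$ extends. If $A$ is thin enough, the image contains all points sufficiently close to $(h_0,p_0)$ uniformly in this strip.
\item The symplectic form pulls back to the constant form $\Omega$.
\item For every $f$ we have $\mathcal H_f=\mathrm{const}+\Omega(G,f)$, and the flow of $\mathcal H_f$ is $G\mapsto G+xf$. In particular, the limit shape equation becomes $G\mapsto G+xs_u$.
\end{enumerate}
Suppose in addition that the loop is a Jordan curve, with closed interior $E\subset\DD$.
\begin{enumerate}[a)]
\setcounter{enumi}{3}
\item There is a unique decomposition $G=I+\Phi$, where $\Phi$ extends $\kappa$-harmonically over $E$, and $I$ extends over $\DD\setminus E$ and vanishes on $\pa\DD$. The two summands lie in complementary Lagrangian subspaces. The actions $I$ are conserved, the angles $\Phi$ move linearly, and the values of the $\mathcal H_f$ determine $I$.
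\item If $E\cap(-E)=\emptyset$, for instance if $h_0'<1/2$ everywhere, the Hamiltonians $\mathcal H_u$ alone determine $I$. If the interiors of $E$ and $-E$ meet, they do not.
\end{enumerate}
\end{theorem}

\begin{proof}
By the Cauchy-Kovalevskaya theorem, $(h_0,p_0)$ extends to a solution of (\ref{EL}) near the circle $x=0$. Its map $z$ is holomorphic and $\pa_yz\neq0$, so it immerses a neighborhood of the circle into $\DD$. This neighborhood is $A$. The intercept $g_0$ is $\kappa$-harmonic on $A$ and gains $L(m-t)$ after one turn.

For small $G\in\mathcal V$, apply (\ref{env}) to $g=g_0+G$. The resulting $(x,y)$ is $C^1$-close to the identity on a smaller annulus. After one turn $x$, $y$ and $h$ gain $0$, $L$ and $Lm$. By Lemma \ref{lem:lin} we obtain a solution near the circle $x=0$, and its Cauchy data are $(h,p)$. These data determine the solution, hence $G$. Conversely, data as in a) give a solution that is close to the original one on a fixed neighborhood of the circle. Its intercept has the same monodromy as $g_0$, so it equals $g_0+G$ with $G$ small. This proves a).

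Locally let $h^*=g^*-xH+yV$, so that $dh^*=V\,dy-H\,dx$ and $p=\pa_yh^*$. For fixed $(x,y)$, the point $z(x,y)$ is a critical point of both $g+xs+yt$ and $g^*-xH+yV$. Hence the variations of $h$ and $h^*$ at fixed $(x,y)$ equal those of $g$ and $g^*$ at fixed $z$. Along the loop this gives
\[
\delta h=\delta G,\qquad \delta p\,dy=\kappa*d\,\delta G ,
\]
which proves b). Integrating by parts,
\[
\delta\mathcal H_f=\int_0^L(f\,\delta p+f^*\delta h')\,dy=\oint(f\,\kappa*d\,\delta G-\delta G\,df^*)=\Omega(\delta G,f).
\]
The right side does not depend on the base point $G$, and c) follows.

The decomposition in d) is Green's representation formula in $A$, written with the Dirichlet Green function of $\DD$. It is unique by the maximum principle. Both subspaces are isotropic, as one sees by contracting the contour inside $E$ or moving it to $\pa\DD$. A function $\Phi$ that is $\Omega$-orthogonal to all Green functions with pole inside $E$ vanishes. In the other direction, moving the contour to $\pa\DD$ gives
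\begin{equation}\label{act}
\Omega(G,f)=\Omega(I,f)=\pm\kappa(0)\int_0^{2\gamma}f(0,v)\,\pa_qI(0,v)\,dv ,
\end{equation}
where $\kappa(0)$ is the value at $q=0$. So the $\mathcal H_f$ determine the Cauchy data of $I$ on $\pa\DD$, and hence $I$. Thus the two subspaces are Lagrangian. Each $f$ extends over $E$, so its flow fixes $I$ and translates $\Phi$.

For e), the boundary value of $s_u$ is the indicator of a half-circle. By (\ref{act}), $\Omega(I,s_u)=0$ for all $u\in(0,\gamma)$ exactly when $\pa_qI(0,v)$ has period $\gamma$ and mean zero. Periodicity means that $I(\zeta)=I(-\zeta)$ near $\pa\DD$. If $E\cap(-E)=\emptyset$, this identity holds on the connected set $\DD\setminus(E\cup-E)$ and extends $I$ to the whole disc. Then $I=0$. If the interiors meet, choose distinct pairs $\pm\zeta_1$ and $\pm\zeta_2$ in the intersection. The sum of the Green functions at $\pm\zeta_1$ minus the sum at $\pm\zeta_2$ is a nonzero $I$ on which all $\Omega(\cdot,s_u)$ vanish.
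\end{proof}

\begin{remark}
The map $\zeta\mapsto-\zeta$ reverses all arrows. The functions $s_u-1/2$ are odd under it, and the integrals missing in e) are the $\mathcal H_f$ with $f$ even. They are found by separating the variables $q$ and $v$.
\end{remark}

\section{Limit shapes in polygons}\label{sec:poly}

\subsection{The result}
Let $D$ be a simple polygon with horizontal and vertical sides. Adjacent sides may be collinear. Let $\chi$ be continuous on $\pa D$ and affine on each side, with slope $0$ or $1$ in the coordinate along that side. On the lattice this means that the edges crossing a side are all empty or all occupied. We assume that an admissible function exists, and we write $X=(x,y)$.

For $\nu\in Q^\circ$, let $k$ be the number of local maxima of $\chi-\nu\cdot X$ along $\pa D$. It does not depend on $\nu$, and it is at most half the number of sides. A \emph{vertex plane} is an affine function whose gradient is a corner of $Q$ and which agrees with $\chi$ at some vertex of $D$. There are finitely many vertex planes.

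\begin{theorem}\label{thm:poly}
Let $|\Delta|<1$, and let $h$ be the limit shape for $(D,\chi)$.
\begin{enumerate}[a)]
\item The liquid region has finitely many components, each simply connected. At every point of $D$ outside its closure, $h$ agrees with a vertex plane.
\item For each component $U$ there are a homeomorphism $X:\DD\to U$, continuous on $\overline\DD$, and a finite Blaschke product $\beta$, such that $\nabla h\circ X=(s,t)\circ\beta$. The degrees $d$ of these products add up to at most $k-1$.
\item The preimages of the marked points under $\beta$ cut $\pa\DD$ into $4d$ arcs. On the $j$-th arc $(s,t)\circ\beta$ is a corner $\nu_j$, and $h$ agrees along its image with a vertex plane $\ell_j=\nu_j\cdot X+g_j$. Let $g$ be the bounded solution of
\[
d\big((\kappa\circ\beta)*dg\big)=0\ \text{ in }\DD,\qquad g=g_j\ \text{ on the $j$-th arc}.
\]
Then $X$ and $h$ are given by (\ref{env}), with $s$ and $t$ composed with $\beta$. In particular $|dg|\leq C|\beta'|$ near each critical point of $\beta$.
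\item The image of each closed arc is a nonconstant analytic curve, whose tangent line turns monotonically between the horizontal and the vertical. Near a regular interior point of this curve, $U$ lies on the convex side, and $|h-\ell_j|$ is comparable to the distance from the curve raised to the power $3/2$.
\end{enumerate}
\end{theorem}

There are finitely many choices for the degrees and the planes $\ell_j$. Modulo automorphisms of $\DD$, a Blaschke product of degree $d$ has $2d-2$ real parameters. The vanishing of $dg$ at its $d-1$ critical points imposes $2d-2$ real equations. For $\Delta=0$ the conductivity is constant and we recover the description of \cite{KO}\cite{ADPZ}. The exponent in d) is the Pokrovsky-Talapov law.

\subsection{The gradient map is a finite covering}
By elliptic regularity $h$ is $C^{2,\alpha}$ in $\LL$, so Lemma \ref{lem:lin} applies there. The map $z$ is nonconstant on each component. Otherwise that component would be closed in $D$ by (R2), and $h$ would be affine with slope in $Q^\circ$, which contradicts the boundary values. Hence $\nabla h$ is an open map on $\LL$, and almost every $\nu\in Q^\circ$ is a regular value.

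\begin{lemma}\label{lem:val}
For every affine function $\ell$, the function $h-\ell$ obeys the maximum and minimum principles on open subsets of $D$. Each regular value $\nu$ is taken by $\nabla h$ at most $k-1$ times in $\LL$.
\end{lemma}

\begin{proof}
Suppose $h=\ell$ on the boundary of an open set $W\subset D$. Then $\nabla\ell$ is the average of $\nabla h$ over $W$, so it lies in $Q$. By Jensen's inequality, replacing $h$ by $\ell$ in $W$ does not increase the energy. By (R1), $h=\ell$ in $W$. This proves the first claim.

Let $F=h-\nu\cdot X$. Each point of $\LL$ with $\nabla h=\nu$ is a nondegenerate saddle of $F$. By the maximum principle, each component of $\{F>\eta\}\subset\overline D$ contains one of the $k$ boundary maxima. Partition these maxima according to their components, treating those outside $\{F>\eta\}$ as singletons. The partition becomes coarser as $\eta$ decreases.

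View the components of $\{F>\eta\}$ as vertices of a graph, and each saddle at level $\eta$ as an edge joining the components of its two upper sectors. A cycle would give a Jordan curve in $\{F\geq\eta\}$ enclosing a lower sector, contrary to the minimum principle. So the graph is a forest. Its edges merge components as soon as the level drops below $\eta$. Each saddle therefore lowers the number of classes by one, and there are at most $k-1$ saddles.
\end{proof}

\begin{lemma}\label{lem:proper}
The map $z:\LL\to\DD$ is proper.
\end{lemma}

\begin{proof}
By (R2) it suffices to rule out points $X_n\in\LL$ that tend to $\pa D$ with $\nabla h(X_n)\to\nu\in Q^\circ$. Fix $\delta<\operatorname{dist}(\nu,\pa Q)$ and put $F=\min(|\nabla h-\nu|,\delta)$. By (R2) this is a locally Lipschitz function on $D$. On $\{F<\delta\}$ equation (\ref{EL}) is uniformly elliptic, so $|D^2h|^2\leq C|\det D^2h|$. Lemma \ref{lem:val} and the area formula give
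\begin{equation}\label{energy}
\int_{\{F<\delta\}}|D^2h|^2\,dx\,dy<\infty .
\end{equation}

Rescale around $X_n$ by $r_n=\operatorname{dist}(X_n,\pa D)$ and pass to a subsequence. The domains converge to a half-plane, a quadrant or the complement of a quadrant. The functions $(h-h(X_n))/r_n$ converge to a Lipschitz function $h_\infty$. The integral (\ref{energy}) is scale invariant, and its part over a disc of radius $O(r_n)$ around $X_n$ tends to zero. So the rescaled functions $F$ converge locally in $W^{1,2}$ to a constant $F_\infty$.

Let $W_n$ be the component of $\{F<\delta/2\}$ containing $X_n$. Suppose it is relatively compact in the disc of radius $r_n$ around $X_n$. Then the open map $\nabla h$ sends it onto the disc of radius $\delta/2$ around $\nu$. For large $n$ this is impossible, because $\int_{W_n}|\det D^2h|\to0$. So every circle around $X_n$ of radius less than $r_n$ has a point with $F<\delta/2$. Along a subsequence the convergence to $F_\infty$ is uniform on almost every rescaled circle, and hence $F_\infty\leq\delta/2$.

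It follows that $|\nabla h_\infty-\nu|\leq\delta$ almost everywhere. But along the boundary one of the partial derivatives of $h_\infty$ equals $0$ or $1$. This is a contradiction.
\end{proof}

Each component $U$ of $\LL$ is thus a branched covering of $\DD$ of some degree $d\geq1$, and the degrees add up to at most $k-1$. For almost every $r<1$ the set $U\cap\{|z|<r\}$ is a planar surface with at most $d$ boundary circles. The Riemann-Hurwitz formula then bounds the number of branch points by $2d-2$. So the covering is unbranched near $\pa\DD$, and we can attach boundary circles to $U$. Near them $B=q+iv$ is a local coordinate.

\subsection{The frozen boundary}

\begin{lemma}\label{lem:bdry}
The intercept $g$ is constant on each boundary arc between marked points. The map $X$ extends continuously to the boundary circles, and it satisfies statement d) of Theorem \ref{thm:poly} with $\ell_j=\nu_j\cdot X+g_j$. The component $U$ is simply connected.
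\end{lemma}

\begin{proof}
Near an open arc, $s$ and $t$ are smooth up to the boundary and constant on it. Since $x$ and $y$ are bounded, (\ref{env}) shows that $dg$ is bounded there and that $\pa_vg\to0$ as $q\to0$. So $g$ has a constant boundary value $g_j$, and it extends analytically across the arc.

\emph{Interior points of an arc.} By (\ref{sym}) we may assume $\nu_j=(0,0)$, so that $u-\gamma/2<v<\gamma/2$. For fixed $X$ consider the $\kappa$-harmonic function $F=xs+yt+g-g_j$, which vanishes at $q=0$. By Lemma \ref{lem:disc}a) its normal derivative is
\[
\phi_X(v)=xS(v)+yT(v)+\pa_qg(0,v),\qquad S(v)=\frac{\sin\gamma}{\pi\sin(\frac\gamma2+v)\sin(\frac\gamma2-v)},\quad T(v)=S(v-u).
\]
The function $\log S$ is strictly convex. So $S/T$ increases from $0$ to $\infty$ along the arc, with positive derivative.

Equation (\ref{env}) says that $F_q=0$ and $F_v/q=0$. This is a linear system for $X$ with coefficients analytic up to $q=0$. At $q=0$ it becomes $\phi_X=\phi_X'=0$, and its determinant $ST'-S'T$ is nonzero. So $X$ is analytic up to the arc, and it maps the arc onto the envelope of the lines $\phi_X(v)=0$. The envelope is not a point $X_0$. Otherwise the function $F$ for $X=X_0$ would have zero Cauchy data, so it would vanish identically, and $X$ would be constant on $U$.

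Differentiating $\phi_X=\phi'_X=0$ along the arc shows that the envelope is regular exactly where $\phi_X''\neq0$. The equation $(\kappa F_q)_q=-\kappa F_{vv}$ gives
\[
\frac{\kappa(q)}{\kappa(0)}F_q=\phi_X-\tfrac12\phi_X''q^2+O(q^3),\qquad F=\phi_X\big(q+O(q^2)\big)-\tfrac16\phi_X''q^3+O(q^4).
\]
At $X=X(q,v)$ we obtain
\[
\phi_X(v)=\tfrac12\phi_X''q^2+O(q^3),\qquad \phi_X'(v)=O(q^2),\qquad h-\ell_j=F=\tfrac13\phi_X''q^3+O(q^4).
\]
Near a regular point, the critical value of $\phi_X$ is a defining function of the envelope. So the distance from $X$ to the envelope is comparable to $q^2$, which gives the exponent $3/2$. This critical value has the sign of $\phi_X''$. So no nearby tangent line passes through $X$, and $X$ lies on the convex side.

\emph{Marked points.} Suppose that $s$ jumps at the point and $t$ is constant near it on the boundary. Choose $x_0$ so that $\tilde g=g+x_0s$ has no jump. Then $\tilde g$ and $t$ are analytic across the point and constant on the boundary, and $t_q\neq0$. Equation (\ref{env}) reads
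\[
(x-x_0)\,ds+y\,dt+d\tilde g=0 .
\]
Let $\delta$ be the distance to the point. We have $d\tilde g\wedge dt=O(q)$, and $|ds\wedge dt|\geq q/C\delta^2$ by Lemma \ref{lem:disc}c). So $x-x_0=O(\delta^2)$, and then $y\to-\tilde g_q/t_q$. Hence $X$ is continuous at the point. On each adjacent arc $\pa_qs(0,v)$ is meromorphic, with a simple pole at the marked point. Dividing the equation of the lines by it shows that the envelope is analytic up to its endpoint, with a vertical tangent there.

\emph{Simple connectivity.} Let $d_D(X',X)$ be the minimum of $\int(dx)^++(dy)^+$ over paths from $X'$ to $X$ in $\overline D$. Then
\begin{equation}\label{obst}
h_+(X)=\min_{X'\in\pa D}\big(\chi(X')+d_D(X',X)\big),
\end{equation}
and there is a similar formula for $h_-$. A point where $h=h_\pm$ is therefore joined to $\pa D$ by a path along which $h$ changes at the extreme rate. Such a path cannot meet $\LL$.

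Suppose a Jordan curve in $U$ encloses a point outside $U$. Then it encloses the image of a boundary circle, and so the image of a marked point. At that point $\nabla h$ is discontinuous, since its limits fill a side of $Q$. By (R3) the point lies on an obstacle. The path joining it to $\pa D$ must cross the Jordan curve, which is impossible.
\end{proof}

\subsection{The frozen region}

\begin{lemma}\label{lem:frozen}
At every point of $D\setminus\overline\LL$ the function $h$ agrees with a vertex plane.
\end{lemma}

\begin{proof}
\emph{Step 1: the obstacles.} In (\ref{obst}) we may use Euclidean shortest paths, which bend only at vertices. Replacing $X'$ by the last boundary point of the path, we may assume that the path is a segment inside $D$. Then $h_+(X)=\chi(X')+(x-x')^++(y-y')^+$. If $X'$ is a vertex, this is the value of a vertex plane at $X$.

Otherwise $X'$ is interior to a side, say a horizontal one. Either $x'=x$, or minimality in $x'$ forces the slope of $\chi$ on this side to be $1$ when $x>x'$ and $0$ when $x<x'$. In both cases $h_+(X)$ is the value of a plane with corner slope that agrees with $\chi$ on the whole side. This is a vertex plane. The same holds for $h_-$.

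It remains to consider the open set $W=\{h_-<h<h_+\}\setminus\overline\LL$. There $h$ is $C^1$ and $\nabla h\in\pa Q$.

\emph{Step 2: on $W$ the gradient is a corner.} Suppose not. By symmetry we may assume that $t=0$ and $0<s<1$ near a point $X_0\in W$. For small $\epsilon>0$ the function
\[
\tilde h=\max\big(h,\ h(X_0)+\epsilon-d_D(\cdot,X_0)\big)
\]
is admissible, and $\pa_y\tilde h=1$ just below $X_0$. Consider the difference quotient
\[
\delta^{-1}\Big(\sigma\big((1-\delta)\nabla h+\delta\nabla\tilde h\big)-\sigma(\nabla h)\Big).
\]
By convexity it is bounded above and decreases as $\delta\downarrow0$. It tends to $-\infty$ just below $X_0$, because $\sigma$ has infinite normal derivative on the open sides of $Q$. This contradicts the minimality of $h$. So $h$ is affine, with corner slope, on each component of $W$.

\emph{Step 3: these planes are vertex planes.} By symmetry we may assume that $h$ equals a constant $g_0$ on an open set. Suppose that $\chi\neq g_0$ at every vertex. Then $\chi=g_0$ only at interior points of sides of slope $1$.

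Use the coordinates $\xi=x-y$ and $\eta=x+y$. Since $h$ is nondecreasing in $x$ and $y$, the set $\{h=g_0\}$ meets each diagonal chord of $D$ in an interval $[\eta_-(\xi),\eta_+(\xi)]$. A nondegenerate interval lies inside $D$, because $h$ is strictly monotone along the diagonal starting from a side of slope $1$. By monotonicity, the endpoints of such an interval continue to nearby $\xi$ as $1$-Lipschitz functions. Continue them over the maximal interval of $\xi$ on which $\eta_+>\eta_-$. At both of its ends $\eta_+-\eta_-$ tends to zero.

We claim that $\eta_+$ is convex. If not, some line $\eta=l(\xi)$ touches its graph at a point $X_0$ and lies strictly above it on a punctured neighborhood. Take a small disc around $X_0$ on which $h\geq g_0$. For small $\delta>0$ we have $h>g_0$ on the part of its boundary where $\eta\geq l(\xi)-\delta$. So for small $\epsilon>0$ the function
\[
h-g_0-\epsilon\,(\eta-l(\xi)+\delta)
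\]
is nonnegative on the boundary of the disc and negative at $X_0$. This contradicts Lemma \ref{lem:val}. In the same way $\eta_-$ is concave. Thus $\eta_+-\eta_-$ is convex and positive and vanishes at both ends, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Each component $U$ is simply connected and maps properly and holomorphically onto $\DD$. So it is conformally a disc, and $z$ becomes a finite Blaschke product $\beta$. The intercept is bounded, so it is determined by its boundary values. In view of Lemmas \ref{lem:lin}--\ref{lem:frozen}, it remains to show that each $\ell_j$ is a vertex plane.

The boundary of $\LL$ consists of finitely many curved analytic arcs, each with the liquid on its convex side. So at all but finitely many points of the $j$-th arc, the concave side lies in $D\setminus\overline\LL$. By Lemma \ref{lem:frozen} and continuity, $\ell_j$ agrees with a single vertex plane at infinitely many points of this arc. These points are not collinear, so the two planes coincide.
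\end{proof}

\begin{remark}
Near an arc with $\nu_j=(0,0)$, let $f$ be the real holomorphic function with $f(iv)=\pi\,\pa_qg(0,v)$. By (\ref{end}) and uniqueness in the Cauchy problem, $g=g_j+\langle f,1\rangle/2\pi$. Equation (\ref{env}) becomes
\[
(xP'+yP_u'+f)^{\dr}(B)=0 .
\]
So the arctic curve determines the nearby limit shape through a linear integral equation. At $\Delta=0$ there is no dressing, and this is the solution of the complex Burgers equation by characteristics.
\end{remark}

\subsection{An example: the cross}
Let $a=b$, and subtract $(x+y)/2$ from the height, so that the corners of $Q$ become $(\pm\frac12,\pm\frac12)$. Let $D$ be the union of $(-2,2)\times(-1,1)$ and $(-1,1)\times(-2,2)$. Let $\chi$ be the boundary value of the function that vanishes on $[-1,1]^2$, equals $y(x-1)/2$ on the right arm, and is invariant under quarter turns. Then $k=4$. By (R1), $h$ is invariant under quarter turns and odd under reflections in the axes and diagonals.

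The liquid region is not empty, since $h$ vanishes on the axes and no plane with corner slope does. It has at most three components, so each of them is invariant under the half turn. Being simply connected, each contains the origin. Hence there is exactly one. Normalize $X(0)=0$. The gradient map reverses orientation, so the symmetry gives $\beta(iw)=-i\beta(w)$. Since $d\leq3$, we get $\beta(w)=w^3$ up to a rotation.

By symmetry, the values $g_j$ on the twelve equal arcs repeat the pattern $(A,-A,0)$. Here $A\neq0$ because $g$ is not constant, and $A$ is an integer because all vertex planes have integer intercepts. The jump by $2A$ occurs at a marked point whose image lies on an axis, at distance $2|A|$ from the origin. So $|A|=1$, and the arctic curve touches the side $x=2$. The boundary slope on that side fixes the sign. The planes are
\[
\frac{y-x}2+1,\qquad \frac{x+y}2-1,\qquad \frac{x-y}2
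\]
and their images under quarter turns.

The variables now separate. Regard $v$ as defined modulo $6\gamma$, and write the step function $g(0,v)$ as $\sum_n\hat g_ne^{i\pi nv/3\gamma}$. Then
\[
g=\sum_n\hat g_n\,\psi_n(q)\,e^{i\pi nv/3\gamma},\qquad (\kappa\psi_n')'=\Big(\frac{\pi n}{3\gamma}\Big)^2\kappa\psi_n,\quad \psi_n(0)=1,\quad \psi_n\text{ bounded}.
\]
Formula (\ref{env}) gives the limit shape for every $|\Delta|<1$, with no unknown parameters.

\section*{Conclusion}

In the disordered phase one linear equation, with conductivity $\pi/Z(q)^2$, governs both the Hamiltonian structure on the cylinder and the limit shapes in polygons. Several questions remain open.

The variables of Theorem \ref{thm:aa} are local and are defined for analytic data, as is natural for an elliptic equation. For loops with self-intersections the flows are still linear, but we have not identified a complete set of integrals. It would also be interesting to find lattice operators whose limits are the integrals $\mathcal H_f$ with $f$ even.

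In Theorem \ref{thm:poly} the parameters of the limit shape solve a finite system of equations. We have not shown that this system has only one solution, so in general the right one is selected by minimizing the energy. We also do not know whether the arctic curves of general polygons are piecewise algebraic when $\gamma/\pi$ is rational. Finally, for $\Delta<-1$ the disc should be replaced by an annulus, and antiferroelectric facets will appear.

\appendix

\section{The free energy from the Bethe ansatz}\label{app}

Here we prove Proposition \ref{prop:sigma}. In a horizontal field the Bethe roots lie on a complex curve, which is studied for square ice in \cite{BO}. We avoid this curve by inserting a small proportion of columns with parameter $u$ into a model whose roots are real. The idea is related to Baxter's $Z$-invariance \cite{Ba}.

Fix $q>0$ and $v\in(u-\gamma/2,u/2)$, and put $u_0=u-v$. Then $0<u_0<\gamma/2$ and $|v|<\gamma/2$. Let $a_0,b_0$ be the weights with parameter $u_0$. Let $2\pi\rho$ be the dressing of $P'$ on the real segment $[-q,q]$, and put $m=\int_{-q}^q\rho$. It is classical that $\rho>0$ on $\RR$ and that $m$ increases with $q$ from $0$ to $1/2$, see \cite{YY}\cite{DKKMT}.

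\subsection{A cylinder with two strips}
Take a ring of $N$ columns with parameter $u_0$ followed by $N'\sim\epsilon N$ columns with parameter $u$, where $N$ and $N'$ are even. Give the weight $e^{N\vartheta}$ to each occupied horizontal edge in one fixed column of such edges. Let $\Lambda$ be the Perron eigenvalue of the row-to-row transfer matrix in the sector with $n\sim mN$ occupied vertical edges. Then
\begin{equation}\label{two}
\Pi(m,\epsilon,\vartheta):=\lim_{N\to\infty}\frac{\log\Lambda}N=\max_{s_0+\epsilon s=m,\ t}\big(\vartheta t-\sigma_{u_0}(s_0,t)-\epsilon\sigma_u(s,t)\big).
\end{equation}
Indeed, consider $M$ rows. The trace of the $M$-th power of the transfer matrix is at most $2^{N+N'}\Lambda^M$. It is bounded below by imposing nearly affine boundary heights on the two strips and using (V1). On the other hand, $\Lambda^M$ is at most the sum of all entries of this power. In any configuration the densities of occupied horizontal edges in different columns agree up to $O(N/M)$. So (V2) gives the upper bound when $N\to\infty$ and then $M/N\to\infty$.

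\subsection{The Perron eigenvalue}
Put $\theta(\lambda)=2\pi\int_0^\lambda K$, $\eta=\gamma/2-u_0$ and $I_j=j-(n+1)/2$. The Bethe equations and the eigenvalue are \cite{KBI}
\begin{gather}
P(\lambda_j)+\frac{N'}NP(\lambda_j+iv)+i\vartheta-\frac1N\sum_l\theta(\lambda_j-\lambda_l)=\frac{2\pi I_j}N,\label{BE}\\
a_0^Na^{N'}\prod_je^{iP(\lambda_j-iu_0)}\left(1+e^{N\vartheta}\frac{b_0^Nb^{N'}}{a_0^Na^{N'}}\prod_j\frac{\sinh(\lambda_j+i\eta+i\gamma)}{\sinh(\lambda_j+i\eta-i\gamma)}\right).\label{EV}
\end{gather}
For distinct roots, (\ref{EV}) is an eigenvalue whenever the Bethe vector is nonzero.

We use the following result of \cite{DKKMT}. For a homogeneous ring of large even length $N$, with $\vartheta=0$ and $n/N$ in a compact subset of $(0,1/2)$, the Perron eigenvalue is given by a real ordered solution of (\ref{BE}). For this solution
\[
\Big|\frac1N\sum_jf(\lambda_j)-\int_{-q}^qf\rho\Big|\leq\frac CN\|f'\|_{L^1(\RR)},
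\]
where $q$ corresponds to the density $n/N$. Applying this to $f=\theta(\lambda-\cdot)$ in (\ref{BE}) gives $\int_0^{\lambda_j}\rho=I_j/N+O(1/N)$.

Consider the Jacobian of (\ref{BE}) at this solution, in the variables $2\pi\rho(\lambda_j)\delta\lambda_j$. It is the identity plus a matrix whose $\ell^\infty$ operator norm is at most $\|K\|_{L^1}+o(1)<1$. The second derivatives of the equations are bounded uniformly in $N$, in a complex $\ell^\infty$ ball of fixed radius. So for small $\epsilon$ and $\vartheta$, uniformly in $N$, the equations have a unique solution in a small ball. It depends analytically on $\vartheta$ and $v$, and its displacement is
\begin{equation}\label{shift}
2\pi\rho(\lambda_j)\,\delta\lambda_j=-\big(\epsilon P+i\vartheta\big)^{\dr}(\lambda_j+iv)+O(\epsilon^2+\vartheta^2)+o(1),
\end{equation}
where the dressing is on the segment with endpoint $B=q+iv$.

This solution gives the Perron eigenvalue. To see this, keep $u_0$ fixed and move $(v,\vartheta)$ along a segment to $(0,0)$. All weights stay positive. At $(0,0)$ the ring is homogeneous, and by uniqueness our solution is that of \cite{DKKMT} for length $N+N'$. Its Bethe vector is nonzero by the Gaudin-Korepin norm formula \cite{KBI}, since the Jacobian is invertible. So (\ref{EV}) equals the simple eigenvalue $\Lambda$ near $(0,0)$. Both are analytic along the segment, so they agree on all of it.

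For real $\lambda_j$, each factor of the last product in (\ref{EV}) has modulus at most $1$ if $\gamma\geq\pi/2$. If $\gamma<\pi/2$, its modulus is at most
\[
\frac{\sin(\gamma+\eta)}{\sin(\gamma-\eta)}\leq\frac{\sin(\gamma/2+\eta)}{\sin(\gamma/2-\eta)}=\frac{a_0}{b_0}.
\]
Since $a_0>b_0$ and $m<1/2$, the second term in the bracket is exponentially small when $\epsilon$ and $\vartheta$ are small. Now (\ref{shift}) and Lemma \ref{lem:disc}a) give
\begin{equation}\label{exp}
\Pi(m,\epsilon,\vartheta)=\Pi(m,0,0)+\vartheta t+\epsilon e+O(\epsilon^2+\vartheta^2),
\end{equation}
where
\[
t=\frac{\langle P_u',1\rangle}{2\pi}=\omega(q,v-u),\qquad e=\log a-\frac{\langle P_u',iP\rangle}{2\pi}.
\]
Also $\Pi(m,0,0)=\log a_0+\langle iP_u,\rho_0\rangle$, where $\rho_0=P'(\cdot-iv)/2\pi$. By (\ref{end}), its derivative in $q$ is $-2\rho(q)\Im(P_u)_+$, while $dm/dq=2\rho(q)Z$. Therefore
\[
\pa_m\Pi(m,0,0)=-\Im(P_u)_+/Z=-V .
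\]

\subsection{The surface tension}
By (\ref{exp}), $\Pi(m,0,\vartheta)$ is differentiable at $\vartheta=0$. So at $\epsilon=\vartheta=0$ the maximum in (\ref{two}) is attained only at the above value of $t$, and the maximizers for nearby $(m,\epsilon)$ converge to it. Put $s_0=m-\epsilon s$ in (\ref{two}). For an upper bound use $-\sigma_{u_0}(s_0,\cdot)\leq\Pi(s_0,0,0)$. For a lower bound choose the horizontal density at which equality holds. Both give
\[
\Pi(m,\epsilon,0)=\Pi(m,0,0)+\epsilon\max_s\big(Vs-\sigma_u(s,t)\big)+o(\epsilon).
\]
Comparing with (\ref{exp}), we obtain $\tau_u(V,t)=e$.

Now vary $q$ and $v$ at fixed $u$, with $s,t,V,H$ as in (\ref{st}). By (\ref{end}),
\[
de=\frac1\pi\Im\big(P_+(P_u')_+\,dB\big)=\frac{Z\Re P_+}\pi\,dV+\frac{\Im P_+}Z\,dt=s\,dV-H\,dt .
\]
The functions $(t,V)$ are local coordinates, by (\ref{CR}) and Lemma \ref{lem:disc}b). So $\pa_V\tau_u=s$ and $\pa_t\tau_u=-H$. The first identity gives $\tau_u(V,t)=Vs-\sigma_u(s,t)$. Since $\tau_u$ is concave in $t$, the second gives, for all $(s',t')\in Q$,
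\[
\sigma_u(s',t')\geq Vs'-\tau_u(V,t')\geq\sigma_u(s,t)+V(s'-s)+H(t'-t).
\]
Thus $(V,H)$ is a subgradient of $\sigma_u$ at $(s,t)$ whenever $u-\gamma/2<v<u/2$.

The three symmetries (\ref{sym}) act on (\ref{st}) by $v\to u-v$, by $v\to v+\gamma$, and by $(u,v)\to(\gamma-u,\gamma-v)$. They extend the conclusion to a dense set of $v$, and continuity extends it to the whole disc. By Lemma \ref{lem:disc}b) we have found a continuous choice of subgradients on $Q^\circ$. Hence $\sigma_u$ is differentiable there, with $\nabla\sigma_u=(V,H)$. \qed

\end{document}
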